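\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Maj}{Maj}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ol}{\overline}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Growth in the symmetric group]{Growth in the symmetric group:\\ a product theorem and approximate subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a symmetric subset of $\Sym(n)$. We prove two results on its growth.
(a) If $\exp(n^\delta)\le |A|\le (n!)^{1-\delta}$ and $A$ supports an almost $(\log n)^3$-wise independent distribution, then $|A^3|\ge |A|^{1+\gamma}$, where $\gamma>0$ depends only on $\delta$.
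(b) If $|A^3|\le K|A|$, then $A$ is covered by $K^C\exp(Cn(\log n)^{3/4})$ cosets of a product of diagonally acting symmetric groups of order at most $|A|$. (The constant $C$ is absolute.)

The first statement is an analogue for $\Sym(n)$ of Helfgott's product theorem, with three factors and an exponent independent of $n$. The second is a polynomial Freiman--Ruzsa theorem for $\Sym(n)$, up to a factor $(n!)^{o(1)}$. The proofs rest on entropy and on the conjugation action on pointwise stabilizers. They do not use the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Results}
In a finite simple group of bounded rank, the known bounds on diameter, mixing time and spectral gap rest on a \emph{product theorem}: a generating set $A$ that is not already very large satisfies $|A^3|\ge|A|^{1+\gamma}$. For $\Sym(n)$ this statement is false. Helfgott, Seress and Zuk \cite{HSZ} accordingly treated random generators of $\Sym(n)$ by another route, starting from expansion on tuples and building $3$-cycles. We show that equidistribution on short tuples restores the product theorem itself.

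Let $\Omega=\{1,\dots,n\}$. A set $A\subset\Sym(n)$ is \emph{symmetric} if $A=A^{-1}$ and $e\in A$. Let $\Omega^{(k)}$ be the set of $k$-tuples of distinct points. A random permutation $\sigma$ is \emph{$k$-uniform} if
\[
\Bigl|\,|\Omega^{(k)}|\cdot\Prob(I^\sigma=I')-1\Bigr|\le n^{-k}\qquad\text{for all }I,I'\in\Omega^{(k)}.
\]
A set is $k$-uniform if some $k$-uniform random permutation takes all its values in it.

\begin{thm}\label{thm:prod}
For every $\delta>0$ there is a $\gamma>0$ such that the following holds for all large $n$. Let $A\subset\Sym(n)$ be symmetric and $\lceil(\log n)^3\rceil$-uniform, with
$\exp(n^\delta)\le|A|\le(n!)^{1-\delta}$. Then
\[|A^3|\ge|A|^{1+\gamma}.\]
\end{thm}

The uniformity hypothesis passes to supersets, and a tiny part of $A$ can guarantee it. For instance, by \cite{Cas}, a ball of radius $O((\log n)^4)$ with respect to two random permutations has the property with probability $1-o(1)$. When $|A|\ge(n!)^\delta$, it is enough that $A$ be $2$-uniform (Proposition \ref{prop:top}).

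For large sets we can drop the hypothesis and describe all sets that fail to grow. Call a subgroup $H\le\Sym(n)$ \emph{standard} if $\Omega$ can be identified with a disjoint union of sets $O_i\times\{1,\dots,r_i\}$ so that $H=\prod_i\Sym(O_i)$, acting on the first coordinates. Young subgroups are the case $r_i=1$.

\begin{thm}\label{thm:pfr}
Let $A\subset\Sym(n)$ be symmetric, with $|A^3|\le K|A|$. Then there is a standard subgroup $H$ with $|H|\le|A|$ such that $A$ is covered by at most
\[K^C\exp\bigl(Cn(\log n)^{3/4}\bigr)\]
right cosets of $H$, where $C$ is absolute.
\end{thm}

Thus, up to factors $(n!)^{o(1)}$, the approximate subgroups of $\Sym(n)$ are genuine subgroups, with polynomial dependence on $K$. This makes the method of Bourgain and Gamburd \cite{BG} available for the large representations of $\Sym(n)$. Write $\mu^{(t)}$ for the $t$-fold convolution of $\mu$.

\begin{cor}\label{cor:gap}
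For all $\delta,\kappa>0$ there is a $c>0$ such that the following holds for all large $n$. Let $\mu$ be a symmetric probability measure on $\Sym(n)$. Suppose that $\mu^{(t)}(Hx)\le(n!)^{-\kappa}$ for all $x$ and all standard subgroups $H$ of index at least $(n!)^{\delta/2}$. Then $\mu$ has norm at most $(n!)^{-c/t}$ in every irreducible representation of dimension at least $(n!)^\delta$.
\end{cor}

For $t=O(n\log n)$ this is a constant spectral gap in those representations. We do not verify the hypothesis for two random generators, and so we do not decide whether they give an expander. Nor do we know whether Theorem \ref{thm:prod} holds for sets of size $\exp(n^{o(1)})$, or whether the last factor in Theorem \ref{thm:pfr} can be replaced by $C^n$.

\subsection{Relation to the previous literature}
The product theorem was proved for $\mathrm{SL}_2(\mathbb F_p)$ in \cite{Hel08}, and for all finite simple groups of bounded rank in \cite{BGT11,PS}. Counterexamples in symmetric groups were given in \cite{PS,Spi}. The quasipolynomial diameter bound of Helfgott and Seress \cite{HS} avoids product theorems. Helfgott \cite{Hel19} later recast it as a weak product theorem, in which the number of factors grows with $n$ and the gain in the exponent tends to $0$.

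The structure theorem of \cite{BGT12} describes approximate subgroups of all groups, but gives no bounds in terms of $K$. Keevash and Lifshitz \cite{KL} proved a polynomial Bogolyubov lemma for subsets of $\Alt(n)$ of density at least $\exp(-n^{1-\epsilon})$. Theorem \ref{thm:pfr} gives coarser information on far sparser sets, down to size $(n!)^{o(1)}$. For abelian groups of exponent $2$, the polynomial Freiman--Ruzsa theorem is in \cite{GGMT}.

Several ideas come from elsewhere. Helfgott and Seress \cite{HS} obtain growth by letting a setwise stabilizer act by conjugation on a pointwise stabilizer; both of our theorems use this action. Lemma \ref{lem:incr} is a version of Babai's splitting lemma \cite{Bab}. Lemma \ref{lem:sparse} adapts Gilmer's argument on union-closed families \cite{Gil} to permutations. We also use conditioning on random coordinates to remove correlations (as in \cite{RT}), the linearity test of \cite{BLR}, and the sampling scheme of Li and El Gamal \cite{LEG}.

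\subsection{Notation}
We write $p^a$ for the image of $p$ under $a$, and $x^a=a^{-1}xa$. For $J\subset\Omega$, the set $A^l_{(J)}$ consists of the elements of $A^l$ fixing $J$ pointwise. Entropy and mutual information are $\HH$ and $\II$; logarithms are natural unless a base is shown. We may assume throughout that $n$ is large.

Let $A$ be symmetric, with $|A^3|\le K|A|$. Ruzsa's triangle inequality gives $|A^l|\le K^l|A|$. If $m_l(H)$ is the number of right cosets of a subgroup $H$ that meet $A^l$, then
\begin{equation}\label{eq:count}
|A|\le|A^2\cap H|\,m_1(H),\qquad |A^l\cap H|\,m_{l'}(H)\le|A^{l+l'}|.
\end{equation}
In particular,
\begin{equation}\label{eq:sub}
|A^l\cap H|\le K^{l+1}|A^2\cap H|.
\end{equation}

\section{Construction of long cycles}

We first show that any set of permutations has a quotient with few cycles on the part of $\Omega$ where the set really varies.

\begin{lem}\label{lem:long}
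Let $N\subset\Sym(n)$ be non-empty and $L=(\log n)^{3/4}$. There are $U\subset\Omega$ and $x\in NN^{-1}$ such that $O(nL/\log n)$ cycles of $x$ meet $U$, and some $|N|e^{-O(nL)}$ elements of $N$ agree on $\Omega\setminus U$.
\end{lem}
\begin{proof}
Let $X$ be uniform on $N$ and $k=\lceil\log n\rceil$. A \emph{probe} chooses independently a uniformly random $(k-1)$-colouring $c$ of $\Omega$ and a set $P$ containing each point independently with probability $1/k$. It reveals $c$, $P$, the images $c^X$ of the colour classes, and $X|_P$. This is $O(n\log k)$ information about $X$.

Let $W_i$ be the outcome of $i$ independent probes, and let $\beta_i=\sum_p\HH(p^X\mid W_i)$. These numbers are non-increasing and lie in $[0,n\log n]$. Fix $i\le\sqrt{\log n}$ with $\beta_i-\beta_{i+1}\le n\sqrt{\log n}$.

Let $V_1,\dots,V_k$ be the classes of a new uniformly random $k$-colouring, and let $W$ consist of $W_i$ and all the sets $V_j,V_j^X$. We can generate this colouring from a pair $(c,P)$ as above, by taking $V_1=P$ and colouring the rest by $c$. Then $W$ is a function of $W_i,c,c^X,P,P^X$, and so
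\[
\HH(X|_{V_1}\mid W)\ge\HH(X|_P\mid W_i,c,c^X,P)-\HH(P^X)\ge\frac{\beta_{i+1}}k-\frac nk\log(ek).
\]
The last step is the chain rule: each $p$ lies in $P$ with probability $1/k$, and conditioning on the earlier points of $P$ reveals less than the whole probe does. By symmetry among the classes,
\begin{equation}\label{eq:product}
\sum_j\HH(X|_{V_j}\mid W)\ge\sum_p\HH(p^X\mid W)-O(n\sqrt{\log n}).
\end{equation}

Let $\nu_p$ be the law of $p^X$ given $W$. Put $s_p=-\log\nu_p(p^X)$ and $U=\{p:s_p>L\}$. Let $X'$ be a conditionally independent copy of $X$ given $W$. Then $x=XX'^{-1}$ preserves each $V_j$. Let $R$ consist of the least point of $U$ in each cycle of $x$ that meets $U$.

Given $W$ and $X'$, we can recover $X|_{V_j}$ from $R\cap V_j$ and $X|_{V_j\setminus R}$: the known arrows of $x$ form cycles and paths, and each path must be closed up. Hence the numbers $2^{-|V_j|}\prod_{p\in V_j\setminus R}e^{-s_p}$ have sum at most $1$ over the possible values of $X|_{V_j}$. By Gibbs' inequality,
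\[
\sum_j\HH(X|_{V_j}\mid W)\le n+\EE\sum_{p\notin R}s_p .
\]
Since $\EE s_p=\HH(p^X\mid W)$, comparison with \eqref{eq:product} gives $L\cdot\EE|R|=O(n\sqrt{\log n})$. That is, $\EE|R|=O(nL/\log n)$.

Given $W$ and $U$, there are at most $e^{nL}$ possibilities for $X|_{\Omega\setminus U}$. So $W$, $U$ and $X|_{\Omega\setminus U}$ together carry $O(nL)$ information about $X$. If $N'$ is the set of elements of $N$ that agree with $X$ off $U$, it follows that $\EE\log(|N|/|N'|)=O(nL)$. Markov's inequality gives an outcome satisfying both bounds.
\end{proof}

From now until the end of the proof of Theorem \ref{thm:pfr}, $A$ is as in that theorem, implied constants are absolute, and
\[E=\log K+n(\log n)^{3/4}.\]
A set is \emph{large} if it lies in $A^{O(1)}$ and has at least $|A|e^{-O(E)}$ elements. A subgroup $H$ is \emph{heavy} if $m_1(H)=e^{O(E)}$; by \eqref{eq:count}, this is the same as containing a large set. An intersection of $O(1)$ heavy subgroups is heavy. The stabilizer of a colouring of $\Omega$ with $(\log n)^{O(1)}$ colours is heavy.

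For $X$ uniform on $A$, define the \emph{rank} of $J\subset\Omega$ by $f(J)=\HH(X|_J)$, and put $f(S\mid J)=f(S\cup J)-f(J)$. The function $f$ is monotone and submodular, and $f(\Omega)=\log|A|$. Restrictions to $J$ correspond to right cosets of the pointwise stabilizer of $J$. Thus \eqref{eq:count} gives, for $2\le l=O(1)$ and every large set $\Sigma$,
\begin{equation}\label{eq:rank}
f(J)=\log\frac{|A|}{|A^l_{(J)}|}+O(E)=\log\bigl|\{a|_J:a\in\Sigma\}\bigr|+O(E).
\end{equation}
In particular $f(J^a)=f(J)+O(E)$ for $a\in A^{O(1)}$.

Call $Z\subset\Omega$ a \emph{separator} if
\[\II(X|_Z\,;X|_{\Omega\setminus Z})=f(Z)+f(\Omega\setminus Z)-f(\Omega)=O(E).\]

\begin{prop}\label{prop:split}
Every $J\subset\Omega$ lies in a separator $\ol J$ with $f(\ol J\mid J)=O(E)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:long} to $N=A^2_{(J)}$. We may delete the points of $J$ from $U$. Put $\ol J=\Omega\setminus U$. Then $|A^4_{(\ol J)}|\ge|N|e^{-O(E)}$, so $f(\ol J)=f(J)+O(E)$.

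The elements $a\in A^2$ with $J^a=J$ form a large set. For such an $a$, the conjugate $x^a$ lies in $A^8_{(J)}$. Moreover, $a|_U$ is determined by $x^a$ together with the image under $a$ of one point from each cycle of $x$ meeting $U$. By \eqref{eq:rank},
\[f(U)\le\log|A^8_{(J)}|+O(E)=f(\Omega)-f(J)+O(E).\qedhere\]
\end{proof}

\section{Closures and bases}

Fix a choice of $\ol J$ for every $J$, and call it the \emph{closure} of $J$. If $A$ were a standard subgroup, the natural closure would be the union of the columns $\{o\}\times\{1,\dots,r_i\}$ that meet $J$. Our task is to recover the columns from the closures.

A set is \emph{negligible} if its rank is $O(E)$. Its pointwise stabilizer is then heavy. Write $S\lesssim S'$ if $S\setminus S'$ is negligible, and $S\approx S'$ if $S\lesssim S'\lesssim S$. We use the following rules, chaining them only a bounded number of times.

\begin{enumerate}
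\item[(R1)] If $Z$ is a separator, then $f(S)=f(S\cap Z)+f(S\setminus Z)+O(E)$, and $f(S\mid Z)=O(E)$ implies $S\lesssim Z$. Complements, unions and intersections of separators are separators.
\item[(R2)] We have $S\lesssim\ol J$ if and only if $f(S\mid J)=O(E)$. If $Z$ is a separator and $J\lesssim Z$, then $\ol J\lesssim Z$. Consequently $\ol{J\cup J'}\approx\ol J\cup\ol{J'}$, and $\ol{J^a}\approx(\ol J)^a$ for $a\in A^2$.
\item[(R3)] If a random set $S$ contains each point of $S_0$ with probability at least $\theta$, then $\EE f(S)\ge\theta f(S_0)$. In particular, if $S$ is always negligible and $\theta>0$ is constant, then $S_0$ is negligible.
\end{enumerate}
Rule (R1) holds because mutual information decreases on passing to subsets, and because $f$ is submodular. Rule (R2) follows from (R1) and Proposition \ref{prop:split}. Rule (R3) is Shearer's lemma \cite{CGFS}.

Let $V\subset\Omega$. Split $V$ into eight parts, placing its points uniformly and independently. A point $p\in\Omega$ is \emph{simple for $V$} if, with probability at least $0.999$, it lies in the closure of exactly one part.

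\begin{lem}\label{lem:dict}
For every $V\subset\Omega$ there are a set $\Omega_V$, containing all but a negligible set of the points simple for $V$, and a map $\pi=\pi_V:\Omega_V\to V$, with the following properties.
\begin{enumerate}
\item[(a)] For $p\in\Omega_V$ and a uniformly random $J\subset V$, the events $p\in\ol J$ and $\pi(p)\in J$ agree with probability at least $0.99$.
\item[(b)] The permutations that preserve $V$ and $\Omega_V$ and commute with $\pi$ form a heavy subgroup.
\item[(c)] For $W\subset V$ we have $\pi^{-1}(W)\approx\ol W\cap\Omega_V$. For $S\subset\Omega_V$ we have $\pi(S)\lesssim\ol S$.
\item[(d)] For each separator $Z$, the set of $p\in\Omega_V$ such that exactly one of $p,\pi(p)$ lies in $Z$ is negligible.
\end{enumerate}
\end{lem}
\begin{proof}
Regard the eight parts as the atoms of three independent uniform sets $J_1,J_2,J_3\subset V$. For a point $p$, let $F(J)=-1$ if $p\in\ol J$, and $F(J)=1$ otherwise. By (R2) and (R3), for all $p$ outside a negligible set, the following holds with probability at least $0.999$: for every union of parts, $p$ lies in its closure exactly when it lies in the closure of one of those parts. If $p$ is also simple, then, with probability at least $0.998$,
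\begin{gather*}
F(J_1\triangle J_2)=F(J_1)F(J_2),\qquad F(V\setminus J_1)=-F(J_1),\\
F(\Maj(J_1,J_2,J_3))=\Maj(F(J_1),F(J_2),F(J_3)),
\end{gather*}
where $\Maj$ is the majority function.

The first identity gives $\sum_W\widehat F(W)^3\ge0.996$. So $F$ agrees with some character $\chi(J)=(-1)^{|J\cap W|}$ with probability at least $0.998$. The second identity shows that $W\ne\emptyset$. The third then gives
\[2^{-|W|}=\EE\,\chi(\Maj(J_1,J_2,J_3))\,\chi(J_1)\ge\tfrac12-0.02 .\]
Hence $W$ is a single point, which we call $\pi(p)$. Let $\Omega_V$ be, for now, the set of these $p$. This gives (a).

Let $a\in A^2$ preserve $V$ and $\Omega_V$; such elements form a large set. Since $\ol{J^a}\approx(\ol J)^a$, rule (R3) and (a) show that $\pi(p^a)=\pi(p)^a$ outside a negligible set $R_a$. By pigeonhole, a large set of these elements share the same $R_a=R$ and the same restriction to $R$. For $a,a'$ in this set, $a'a^{-1}$ fixes $R$ pointwise and commutes with $\pi$ on $\Omega_V\setminus R$. Removing $R$ from $\Omega_V$ gives (b). By (b) and \eqref{eq:rank}, $f(\pi(S)\mid S)=O(E)$, which is the second half of (c).

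For the first half, let $J\subset V$ be uniform and $J'=J\triangle W$. By (R2),
\[\ol J\,\triangle\,\ol{J'}\lesssim\ol W\lesssim\ol J\cup\ol{J'}.\]
If $\pi(p)\in W$, then $p$ lies in the left-hand set with probability at least $0.98$. If $\pi(p)\notin W$, then $p$ lies outside the right-hand set with probability at least $0.48$. Now apply (R3).

For (d), let $S=\{p\in Z\cap\Omega_V:\pi(p)\notin Z\}$. Then $\pi(S)\lesssim\ol S\lesssim Z$, so $\pi(S)$ is negligible. Hence so is $S\lesssim\ol{\pi(S)}$. The same applies to $\Omega\setminus Z$.
\end{proof}

We now find a set that plays the role of one point from each column. Columns may have many different sizes. To lose only $O(E)$, we treat all sizes at once.

\begin{prop}\label{prop:basis}
There is a set $T$ with $\ol T\approx\Omega$ such that $\ol{T_1}\cap\ol{T_2}$ is negligible for every partition $T=T_1\sqcup T_2$. In particular,
\begin{equation}\label{eq:add}
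f(T_1)+f(T_2)=\log|A|+O(E).
\end{equation}
\end{prop}
\begin{proof}
Let $\theta>0$ be a small absolute constant. The constants in $O(E)$ may depend on it; those in $O(\theta^2)$ will not.

For $\tau\in[0,\theta]^\Omega$, let $V$ contain each $p$ independently with probability $\tau_p$, and put $u_p=\Prob(p\in\ol V)\ge\tau_p$. The map $\tau_p\mapsto\max(0,\tau_p+\theta-u_p)$ is continuous and sends $[0,\theta]^\Omega$ to itself. Take $\tau$ to be a fixed point, by Brouwer's theorem. Then $u_p\ge\theta$ for all $p$, with equality on $\Omega_+=\{p:\tau_p>0\}$. As $\ol V\lesssim\ol{\Omega_+}$, rule (R3) gives $\ol{\Omega_+}\approx\Omega$.

Split $V$ into eight random parts. They can be coupled to lie inside eight independent copies of $V$, since the probability that $p$ lies in a part, given the earlier parts, is at most $\tau_p$. Apply (R2) and (R3). For all $p\in\Omega_+$ outside a negligible set, the probability that $p$ lies in the closures of two parts is $O(\theta^2)$, and so is the probability that it lies in $\ol V$ but in the closure of no part. By Markov's inequality, the probability that $p\in\ol V$ and $p$ is not simple for $V$ is then $O(\theta^2)$.

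Let $J$ be a uniformly random subset of $V$. Define a pseudometric by letting $\rho(p,q)$ be the probability that $\ol V$ or $\ol J$ contains exactly one of $p,q$. For each fixed $V$, Lemma \ref{lem:dict}(d) and (R3) show that $\{p\in\Omega_V:\rho(p,\pi_V(p))>\theta^2\}$ is negligible. Using (R3) once more, now over $V$, we get a subset $\Omega_0\approx\Omega_+$ of $\Omega_+$ with this property:
\begin{quote}
$(*)$ For $p\in\Omega_0$, except with probability $O(\theta^2)$, if $p\in\ol V$ then $p\in\Omega_V$ and $\rho(p,\pi_V(p))\le\theta^2$.
\end{quote}
Let $T$ be a maximal subset of $\Omega_0$ whose points are at distance more than $2\theta^2$ from each other.

Given $p\in\Omega_0$, choose $t\in T$ with $\rho(p,t)\le2\theta^2$. By $(*)$, both $\pi_V(p)$ and $\pi_V(t)$ are defined with probability at least $\theta-O(\theta^2)$. When they are defined and different, $\ol J$ contains exactly one of $p,t$ with conditional probability at least $0.48$; so this case has probability $O(\theta^2)$. Thus $p$ lies in $\pi_V^{-1}(\pi_V(T\cap\Omega_V))$ with probability at least $\theta/2$. That set is $\lesssim\ol T$ by Lemma \ref{lem:dict}(c). By (R3), $\Omega_0\lesssim\ol T$, and hence $\ol T\approx\Omega$.

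Now let $T=T_1\sqcup T_2$ and $Y=\ol{T_1}\cap\ol{T_2}$. Since $Y$ is a separator, $\ol{T_i}\lesssim\ol{T_i\cap Y}\cup(\Omega\setminus Y)$. Therefore $f(T_i\cap Y)=f(Y)+O(E)$. Let $V_1$ be the set of points of $V$ within distance $\theta^2$ of $T_1$, and let $Z=\ol{V_1}$. By Lemma \ref{lem:dict}(c),
\[
\pi_V^{-1}(V_1)\lesssim Z,\qquad(\Omega\setminus\ol V)\cup\pi_V^{-1}(V\setminus V_1)\lesssim\Omega\setminus Z.
\]
By $(*)$, the first left-hand side contains each point of $T_1$ with probability at least $\theta/2$. The second contains each point of $T_2$ with probability $1-O(\theta^2)$. By (R1) and (R3),
\[
f(Y)+O(E)\ge\EE f(Y\cap Z)+\EE f(Y\setminus Z)\ge\bigl(1+\theta/2-O(\theta^2)\bigr)f(Y)-O(E).
\]
For $\theta$ small this forces $f(Y)=O(E)$. Equation \eqref{eq:add} follows from (R1).
\end{proof}

\section{Approximate subgroups and spectral gaps}

It remains to find a Young subgroup on $T$. For a partition $\Pi$, write $\Pi(q)$ for the block containing $q$.

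\begin{lem}\label{lem:tile}
Let $X,X'$ be independent, identically distributed random bijections $T\to T^*$ between subsets of $\Omega$. Let $\Delta\ge n\log\log n$. Suppose that $h=\sum_{p\in T}\HH(p^X)$ and $\HH(XX'^{-1})$ are both at most $\HH(X)+\Delta$. Then $T^*$ has a partition $\Pi$ with
\[\sum_{q\in T^*}\log|\Pi(q)|\le\HH(X)+O(\Delta),\qquad\sum_{p\in T}\HH(\Pi(p^X))=O(\Delta).\]
\end{lem}
\begin{proof}
Let $p\in T$ be uniform, $q=p^X$ and $p'=q^{X'^{-1}}$. Then $p\to q\to p'$ is a Markov chain with uniform marginals, and $\HH(q\mid p)=\HH(q\mid p')=h/|T|$. Also
\[|T|\,\HH(q\mid p,p')\ge\HH(X\mid XX'^{-1})=2\HH(X)-\HH(XX'^{-1}).\]
Hence $|T|\,\II(q;p'\mid p)\le2\Delta$.

Let $P_q$ and $Q_p$ be the laws of $p'$ given $q$ and given $p$. Take independent standard exponential variables $\xi=(\xi_y)_{y\in T}$, and let $\phi(q)$ be the $y$ minimizing $\xi_y/P_q(y)$. It has law $P_q$. Let $\Pi$ be the partition into fibres of $\phi$. Then
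\[\EE\sum_q\log|\Pi(q)|=|T|\,\HH(q\mid\phi(q),\xi)\le h.\]

List $T$ in increasing order of $\xi_y/Q_p(y)$, and let $r$ be the position of $\phi(q)$. Condition on $p$, $q$ and $\phi(q)=y$. Then $\xi_y$ has mean $P_q(y)$. Given $\xi_y$, each other $y'$ precedes $y$ with probability at most $\xi_yQ_p(y')/Q_p(y)$. So $r$ has conditional mean at most $1+P_q(y)/Q_p(y)$. Using $\log(1+t)\le\log t+1/t$, we get $\EE\log r\le\II(q;p'\mid p)+1$. Comparison with the distribution on $\{1,\dots,n\}$ proportional to $1/r$ gives
\[\HH(\phi(q)\mid p,\xi)\le\HH(r)\le\II(q;p'\mid p)+O(\log\log n).\]

Call the two sums in the statement $\alpha$ and $\beta$. We have shown that $\EE\alpha\le h$ and $\EE\beta=O(\Delta)$. Both $\beta$ and $\alpha+\beta-h$ are always non-negative, so both are $O(\Delta)$ for some $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pfr}]
Take $T$ from Proposition \ref{prop:basis}, and partition it uniformly at random into $T_1$ and $T_2$. The chain rule gives $\EE\sum_{p\in T_1}f(p\mid T_2)\le\EE f(T_1)$. So we can fix a partition with
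\[\sum_{p\in T_1}f(p\mid T_2)+\sum_{p\in T_2}f(p\mid T_1)\le f(T_1)+f(T_2).\]
By \eqref{eq:add}, $f(T_1\mid T_2)=f(T_1)+O(E)$, and likewise with the indices exchanged. Hence the sum over $T_i$ above is $f(T_i)+O(E)$.

Let $X$ be uniform on $A$, and condition on $X|_{T_2}$ and on the set $T_1^X$. The two quantities
\[\sum_{p\in T_1}\HH(p^X)-\HH(X|_{T_1})\qquad\text{and}\qquad f(T_1)-\HH(X|_{T_1})\]
are $O(E)$ on average over the conditioning, and are always at least $-O(E)$. Fix an outcome for which both are $O(E)$. Since $A^2$ has at most $e^{f(T_1)+O(E)}$ restrictions to $T_1$, Lemma \ref{lem:tile} applies to $X|_{T_1}$ with $\Delta=O(E)$.

The pattern $(\Pi(p^X))_{p\in T_1}$ has entropy $O(E)$. So some pattern is shared by $e^{f(T_1)-O(E)}$ different restrictions $X|_{T_1}$. Pull $\Pi$ back to $T_1$ by this pattern. Then $A^2$ contains $e^{f(T_1)-O(E)}$ elements that preserve each block and are distinct on $T_1$. Multiplying them by $A^2_{(T_1)}$ gives a large set.

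Do the same for $T_2$. By \eqref{eq:add}, we obtain a partition of $T$ into blocks $B$ such that
\begin{equation}\label{eq:young}
\prod_B|B|!\le|A|e^{O(E)},
\end{equation}
and such that the subgroup preserving every block is heavy.

Now apply Lemma \ref{lem:dict} with $V=T$. By Proposition \ref{prop:basis}, (R2) and (R3), all points outside a negligible set are simple for $T$. So $\Omega_T\approx\Omega$. Let $W$ be the set of $t\in T$ with $|\pi^{-1}(t)|>\log n$. As $|W|\le n/\log n$, the set $W$ is negligible, and so is $\pi^{-1}(W)\lesssim\ol W$.

For $t\in T\setminus W$, call $\{t\}\cup(\pi^{-1}(t)\setminus T)$ a \emph{column}. The columns are disjoint, and the points outside them form a negligible set. By Lemma \ref{lem:dict}(b), the subgroup permuting the columns is heavy. Number the points of each column, starting with $t$. Colour each point by its number and the size of its column.

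Let $H$ consist of all permutations that fix the points outside the columns, permute the columns, and preserve the colours and the blocks $B$. It is an intersection of four heavy subgroups, so it is heavy. It is standard and acts faithfully on $T$, so $|H|\le|A|e^{O(E)}$ by \eqref{eq:young}. Finally, fix points one at a time until $|H|\le|A|$. The group stays standard, and the total loss in index is $e^{O(E)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
We use the weighted Balog--Szemer\'edi--Gowers lemma \cite{BG,BGGT}, with unnormalized $\ell^2$ norms. It states that if $\nu$ is a symmetric probability measure, $K\ge2$ and $\|\nu*\nu\|\ge\|\nu\|/K$, then there are a symmetric set $A$ and an element $x$ with
\[|A^3|\le K^{O(1)}|A|,\qquad|A|\le K^{O(1)}\|\nu\|^{-2},\qquad\nu(Ax)\ge K^{-O(1)}.\]
Take $K=(n!)^\gamma$, with $\gamma$ small in terms of $\delta$ and $\kappa$. Each $\nu=\mu^{(2^it)}$ inherits the bound on cosets. If $\|\nu\|^2\ge(n!)^{-1+2\delta/3}$, then Theorem \ref{thm:pfr} rules out such an $A$, and so $\|\nu*\nu\|\le\|\nu\|/K$.

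Hence $n!\,\|\mu^{(t')}\|^2\le(n!)^{2\delta/3}$ for some $t'=O_{\delta,\kappa}(t)$. The left side is the sum of $\lambda^{2t'}$ over the eigenvalues $\lambda$ of $\mu$ in the regular representation. Each eigenvalue we wish to bound occurs there at least $(n!)^\delta$ times, so it satisfies $\lambda^{2t'}\le(n!)^{-\delta/3}$.
\end{proof}

\section{The product theorem}

We begin with large sets.

\begin{prop}\label{prop:top}
For every $\delta>0$ there is a $\gamma>0$ such that, for large $n$, every symmetric $2$-uniform set $A$ with $(n!)^\delta\le|A|\le(n!)^{1-\delta}$ satisfies $|A^3|\ge|A|^{1+\gamma}$.
\end{prop}
\begin{proof}
Suppose not, and let $H$ be given by Theorem \ref{thm:pfr}. Call an orbit \emph{small} if it has at most $n^{1-\delta/2}$ points. Call two distinct points \emph{twins} if they have the same stabilizer. Since $H$ is standard and $|H|\le(n!)^{1-\delta}$, at least $\delta n/3$ points lie in a small orbit or have a twin. Designate one twin for each point that has any.

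Let $t$ be large in terms of $\delta$, and $N$ large in terms of $t$. Take independent $2$-uniform $\sigma_1,\dots,\sigma_N\in A$, and put $H'=\bigcap_iH^{\sigma_i}$. By \eqref{eq:count}, $|H'|\ge|A|(n!)^{-O(N\gamma)-o(1)}$.

Fix a point $p$. With probability at least $1-1/t$, it lies in a small orbit of $t$ of the groups $H^{\sigma_i}$, or has a twin in $t$ of them. The probability that some other point shares a small orbit with $p$ in $t$ of these groups is at most $2^Nn(2n^{-\delta/2})^t=o(1)$. The probability that its designated twins in two of them coincide is $o(1)$.

So, for some choice of the $\sigma_i$, all but $2n/t$ points are fixed by $H'$ or have $t$ twins in $H'$. An element of $H'$ is then determined by its values at $3n/t$ points, whence $|H'|\le n^{3n/t}$. For $\gamma$ small this is a contradiction.
\end{proof}

Smaller sets need a different argument. We will show that, if $A$ does not grow, then fixing almost $\log_n|A|$ random points uses up nearly all of $A$. Stabilizing the same points as a set costs much less, and conjugation will turn this difference into a contradiction.

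Elements of small support would obstruct this argument. The first lemma will show that there are few of them.

\begin{lem}\label{lem:sparse}
There is an absolute $\eta_0>0$ with the following property. If $x,x'$ are independent, identically distributed permutations and $\Prob(p^x\ne p)\le\eta_0$ for every $p$, then $\HH(xx')\ge\frac32\HH(x)$.
\end{lem}
\begin{proof}
For $p=1,\dots,n$ in turn, reveal $q=p^x$ and $z=q^{x'}$. Condition at each step on the earlier steps. The entropies $\HH(q,z)$ add up to $2\HH(x)$, and the entropies $\HH(z)$ add up to at most $\HH(xx')$. So it suffices to show that $\HH(q\mid z)\le\frac14\HH(q,z)$ on average at each step.

Fix the revealed values of $x$. Let $\pi$ be the law of $q$, let $u_0$ be its most likely value, and put $m=1-\pi_{u_0}$. Then $\HH(q)\ge m\log2$ and $\HH(q)\ge m\log(1/m)$. Let $e_u$ be the probability that $x'$ moves $u$, given the revealed values of $x'$. We will average over those values; note that $\EE e_u\le\eta_0$.

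Put $\alpha_u=\Prob(z=u=q)$ and $\beta_u=\Prob(z=u\ne q)$. By first specifying whether $z=q$, we get
\[
\HH(q\mid z)\le\sum_u\psi_u+\sum_u\pi_ue_u\log\frac1{\pi_u},
\]
where $\psi_u=\alpha_u\log(1+\beta_u/\alpha_u)+\beta_u\log(1+\alpha_u/\beta_u)$. The second sum has mean at most $\eta_0\HH(q)$.

Let $\beta=\sum_{u\ne u_0}\pi_ue_u$, so that $\EE\beta\le\eta_0m$. We have $\psi_{u_0}\le\beta\log(e/\beta)$. For other $u$, use $\psi_u\le2\sqrt{\alpha_u\beta_u}\le\alpha_u/10+10\beta_u$. Thus
\[
\sum_u\psi_u\le\frac m{10}+\bigl(10\beta+\beta\log(e/\beta)\bigr)+10\pi_{u_0}e_{u_0}.
\]
The first term is at most $0.15\,\HH(q)$. By concavity, the second has mean $O(\sqrt{\eta_0})\HH(q)$. The third is at most $\frac14\HH(z\mid q)$ when $e_{u_0}\le\exp(-40)$. That condition fails with probability $O(\eta_0)$, and then we simply use $\HH(q\mid z)\le\HH(q)$. The claim follows for $\eta_0$ small.
\end{proof}

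Next we transfer uniformity from $A$ to the stabilizer of a random set. Let $\ell=\lceil\log n\rceil$, and let $\Omega'\subset\Omega$. A random permutation $y$ of $\Omega'$ is \emph{scattered, of degree $s$}, if there is a conjugation-invariant random permutation $y^*$ of $\Omega'$, always moving exactly $s$ points, such that
\[|\Prob(P^y=P')-\Prob(P^{y^*}=P')|\le n^{-10\ell}\]
for all $\ell$-tuples $P,P'$. This error is negligible in all our computations, which we therefore carry out for $y^*$. Let $J_\tau$ contain each point independently with probability $\tau$.

\begin{lem}\label{lem:noise}
Fix $\epsilon>0$. Let $A$ be symmetric and $k$-uniform, with $k=\lceil(\log n)^3\rceil$. Let $1/n\le\tau\le1/2$ and $0\le\tau'\le(1-\epsilon)\tau$. Suppose that, with probability $1-o(1)$, some element of $A^l_{(J_\tau)}$ moves at least $s_0$ points. Then, with probability $1-o(1)$, the set $A^{l+2}_{(J_{\tau'})}$ supports a scattered permutation of $\Omega\setminus J_{\tau'}$ of degree at least $s_0$.
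\end{lem}
\begin{proof}
Choose $y_0\in A^l_{(J_\tau)}$ moving as many points as possible. Let $\sigma\in A$ be $k$-uniform and independent of $J_\tau$, and put $J=J_\tau^\sigma$ and $y=y_0^\sigma$. Then $J$ is distributed as $J_\tau$. Keep each of its points with probability $\tau'/\tau$ to get a set $J'$, distributed as $J_{\tau'}$.

Consider an event of the form ``$y$ moves exactly $s$ points and $P^y=P'$'', with $P,P'$ of length at most $\ell$. Let $\phi(J)$ be its probability given $J$. Let $\phi^*(J)$ be the same probability when $\sigma$ is uniform on $\Sym(n)$.

Expand $\phi-\phi^*$ in the orthonormal basis
\[\chi_T(J)=\prod_{p\in T}\frac{1_{p\in J}-\tau}{\sqrt{\tau(1-\tau)}},\qquad\text{noting that }|\chi_T|\le n^{|T|/2}.\]
The coefficient of $\chi_T$ involves $\sigma^{-1}$ only on $T$, $P$ and $P'$. By $k$-uniformity, the part with $|T|\le k/10$ has $L^2$ norm at most $n^{-k/2}$. Conditional expectation given $J'$ sends $\chi_T$ to the corresponding basis function for $\tau'$, times a factor at most $(\tau'/\tau)^{|T|/2}$. Hence
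\[\|\EE(\phi-\phi^*\mid J')\|_2\le n^{-k/2}+(1-\epsilon)^{k/20}.\]

There are $\exp(O((\log n)^2))$ events. So, with probability $1-o(1)$, all these conditional differences are at most $n^{-20\ell}$. With probability $1-o(1)$ there is also an $s\ge s_0$ such that, given $J'$, the element $y$ moves exactly $s$ points with probability at least $1/(2n)$. Condition on this event. When $\sigma$ is uniform on $\Sym(n)$, the resulting law is invariant under conjugation by $\Sym(\Omega\setminus J')$; it serves as $y^*$.
\end{proof}

\begin{lem}\label{lem:incr}
Given $\epsilon,\eta>0$ and $l$, there are $\epsilon',\gamma>0$ such that the following holds when $n$ and $d=\log_n|A|$ are large. Let $A$ be symmetric, with $|A^3|\le|A|^{1+\gamma}$ and $d\le n/2$. Suppose that at most $|A|^{\epsilon/2}$ elements of $A^{2l+4}$ move at most $\eta n$ points. Let $|J|\le(1-\epsilon)d$, and suppose that $A^l_{(J)}$ supports a scattered permutation of $\Omega'=\Omega\setminus J$ of degree at least $n/2$. Then $B=A^2_{(J)}$ satisfies
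\[\avg_{I\in(\Omega')^j}\log_n|I^B|\ge(1-\epsilon)j\qquad\text{for }1\le j\le\epsilon'd.\]
\end{lem}
\begin{proof}
Note that $|B|\ge|A|^\epsilon$. Suppose that the inequality fails for some $j$.

For a set $B'$, call $q$ a \emph{frequent image} of $p$ if at least $n^{-3}|B'|$ elements of $B'$ send $p$ to $q$; those elements form a \emph{frequent fibre}. Consider the sets $B'$ reached from $B$ by passing fewer than $j$ times to a frequent fibre. For one of them, the average over $p\in\Omega'$ of $\log_n$ of the number of frequent images is less than $1-\epsilon$. Otherwise the desired inequality would follow by induction on the length of $I$, using $\log\sum_{i=1}^wx_i\ge\log w+\frac1w\sum_i\log x_i$.

Delete from this $B'$ every element that sends some point to an image that is not frequent. We get $S\subset B$ with $|S|\ge|B|n^{-3j}$ such that
\[Z=\{p\in\Omega':|p^S|\le n^{1-\epsilon/2}\}\]
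has at least $\epsilon|\Omega'|/2$ points.

Let $t=\lceil12/\epsilon\rceil$, and let $N$ be large in terms of $\epsilon$ and $\eta$. Independently, choose copies $y_1,\dots,y_N$ of the scattered permutation and uniform elements $a_1,\dots,a_N\in S$. Consider the map
\[(a_i)_{i\le N}\longmapsto\bigl((y_1a_1)^{-1}y_ia_i\bigr)_{2\le i\le N}\in\bigl(A^{2l+4}_{(J)}\bigr)^{N-1}.\]
With probability at least $1/2$, the fibre through $(a_i)$ has size at least
\[\tfrac12|S|^N\bigl|A^{2l+4}_{(J)}\bigr|^{-(N-1)}>|A|^{\epsilon/2},\]
by \eqref{eq:sub}, provided $\epsilon'$ and $\gamma$ are small. For $(a_i')$ in this fibre, the element $h=y_ia_i'(y_ia_i)^{-1}\in A^{2l+4}_{(J)}$ does not depend on $i$, and it determines $(a_i')$. It satisfies $h^{y_i}\in Sa_i^{-1}$ for all $i$. We show that, with probability more than $1/2$, every such $h$ moves at most $\eta n$ points. This will be a contradiction.

Let $\Gamma_i=\{(p,q):p\in Z,\ q\in p^{Sa_i^{-1}}\}$. This directed graph has at most $n^{2-\epsilon/2}$ edges. So at most $n^{1-\epsilon/4}$ vertices have in-degree above $n^{1-\epsilon/4}$. Delete the edges into them, and call the result $\Gamma_i'$. For distinct $p,q\in\Omega'$,
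\[\Prob\bigl(p^{y_i}\ne p\ \text{ and }\ (p^{y_i},q^{y_i})\in\Gamma_i'\bigr)=O(n^{-\epsilon/4}).\]
Indeed, the in-degree bound deals with the case $q^{y_i}=q$; the cases $p^{y_i}=q$ and $q^{y_i}=p$ have probability $O(1/n)$; and every other image pair has probability $O(n^{-2})$. So, with probability $1-o(1)$, no pair satisfies this event for $t$ indices $i$.

On the other hand, a point $p\in\Omega'$ has $p\ne p^{y_i}\in Z$ with probability at least $\epsilon/5$. So, with probability at least $0.9$, all but $\eta n/2$ points of $\Omega'$ satisfy this for at least $t$ indices. If $h$ sends such a point $p$ to $q\ne p$, then $(p^{y_i},q^{y_i})\in\Gamma_i$ for those indices, and one of these edges must have been deleted. This leaves at most $Nn^{1-\epsilon/4}$ possible $q$. Thus $h$ moves at most $\eta n$ points.
\end{proof}

The last ingredient is proved in Appendix \ref{sec:orbit}.

\begin{lem}\label{lem:orbit}
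Fix $0<\eta<1/2$, and let $n$ be large. Let $y$ be a scattered permutation of $\Omega'$ of degree at least $n/2$. Then some $O(\log(1/\eta))$ values of $y$ generate a group with an orbit that misses at most $\eta n/2$ points of $\Omega'$. The implied constant is absolute.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Let $\epsilon$ be small in terms of $\delta$. Suppose that $|A^3|\le|A|^{1+\gamma}$, where $\gamma$ is chosen last. Put $d=\log_n|A|\ge n^\delta/\log n$.

Let $r$ be least with $(2/3)^r\le\epsilon/4$, and let $\eta=2^{-r-1}\eta_0$. Then $\log(1/\eta)=O(\log(1/\epsilon))$. Let $\Sigma_m$ be the set of elements of $A^m$ moving at most $\eta n$ points. Conjugate a uniform element of $\Sigma_m$ by an independent $2$-uniform element of $A$. The result has entropy at least $\log|\Sigma_m|$, and moves each point with probability at most $2\eta$. Applying Lemma \ref{lem:sparse} $r$ times gives $(3/2)^r\log|\Sigma_m|\le\log|A^{2^r(m+2)}|$. Hence, for each fixed $m$ and for $\gamma$ small,
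\begin{equation}\label{eq:few}
|\Sigma_m|\le|A|^{\epsilon/2}.
\end{equation}
By Proposition \ref{prop:top}, we may assume that $d\le\eta n/2$.

For $\tau=(1-2\epsilon)d/n$, we have $|A^2_{(J_\tau)}|\ge|A|^\epsilon$ with probability $1-o(1)$. By \eqref{eq:few}, this set then contains an element moving more than $\eta n$ points. Lemma \ref{lem:noise} gives a scattered permutation of degree at least $\eta n$ at density $(1-3\epsilon)d/n$. A product of $\lceil3/\eta\rceil$ independent copies of it fixes each point of its domain with probability at most $e^{-3}+o(1)$. So some such product moves at least $n/2$ points. Apply Lemma \ref{lem:noise} again. We get an $l=O(1/\eta)$ such that, for each $\tau\le(1-4\epsilon)d/n$, with probability $1-o(1)$, the set $J=J_\tau$ satisfies the hypotheses of Lemma \ref{lem:incr}.

Let $M=\lceil1/\epsilon'\rceil$. Take coupled random sets $\emptyset=J_0\subset\dots\subset J_M$, with $J_i$ of density $(i/M)(1-4\epsilon)d/n$. With probability $1-o(1)$, each step adds at least $j=\lfloor(1-5\epsilon)d/M\rfloor$ uniformly random new points. Put $s(J)=\log_n|A^2_{(J)}|$. For $B=A^2_{(J)}$ and any tuple $I$, \eqref{eq:sub} gives
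\[s(J\cup I)+\log_n|I^B|\le\log_n|A^4_{(J)}|\le s(J)+5\gamma d.\]
By Lemma \ref{lem:incr},
\[\EE s(J_M)\le d-(1-\epsilon)Mj+O(M\gamma d)+o(d)\le7\epsilon d.\]
We can therefore fix a set $J$ with $|J|\le d$ and $s(J)\le14\epsilon d$ such that $A^l_{(J)}$ supports a scattered permutation of degree at least $n/2$. Lemma \ref{lem:orbit} gives $y_1,\dots,y_v\in A^l_{(J)}$, with $v=O(\log(1/\epsilon))$, generating a group with an orbit $O$ of size at least $(1-\eta)n$.

The number of $a\in A^2$ with $J^a=J$ is at least
\[|A|\Big/\binom n{|J|}\ge(d/e)^d\ge|A|^{\delta/2}.\]
To each such $a$, attach the conjugates $y_1^a,\dots,y_v^a\in A^{l+4}_{(J)}$ and the image of one fixed point of $O$. By \eqref{eq:sub}, these data take at most $n|A|^{15\epsilon v}$ values. If $a$ and $a'$ have the same data, then $a'a^{-1}$ commutes with every $y_i$ and fixes a point of $O$. So it fixes $O$ pointwise, and lies in $\Sigma_4$. By \eqref{eq:few},
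\[\delta/2\le15\epsilon v+\epsilon=O(\epsilon\log(1/\epsilon)).\]
This is false for $\epsilon$ small.
\end{proof}

\appendix
\section{Orbits of scattered permutations}\label{sec:orbit}

\begin{proof}[Proof of Lemma \ref{lem:orbit}]
Let $y$ have degree $\mu|\Omega'|$, so that $\mu\ge1/2$. Suppose that $O(\log n)$ values of $y^*$ have been revealed, and take a point that occurs in none of them, as a source or as an image. By conjugation invariance, it is moved with probability $\mu+O((\log n)/n)$, and it is sent to any given other point with probability $O(1/n)$.

Take independent copies $y_1,\dots,y_m$ of $y$, with $m$ a large absolute constant. Put $\kappa=(m-1)\mu$, and let $h$ be least with $\kappa^h\ge n^{0.7}$. Then $m^h\le n^{0.76}$ and $2h\le\ell$. Consider the positive words of length $h$ in the $y_i$ with no two consecutive letters equal. Fix $p\in\Omega'$, and let $Z$ count the words whose trajectory from $p$ never repeats a point. Then
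\[\EE Z=(1+o(1))\,m\mu\,\kappa^{h-1}\ge(1-o(1))\kappa^h.\]

Now consider pairs of these words. The expected number of pairs with longest common prefix of length $i$, whose trajectories do not meet again, is at most $(1+o(1))\kappa^{h-i}\,\EE Z$. The expected number of pairs whose trajectories do meet again is $O(m^{2h}h^2/n)\le n^{0.6}$. Thus $\EE Z^2\le(1+2/\kappa+o(1))(\EE Z)^2$.

By the inequalities of Chebyshev and Markov, the orbit of $p$ has at least $n^{2/3}$ points with probability at least $0.99$. Fix $y_1,\dots,y_m$ so that at least $99\%$ of $\Omega'$ lies in orbits of that size.

For two such orbits $O_1,O_2$, a new copy of $y$ sends on average $(1+o(1))\mu|O_1||O_2|/|\Omega'|$ points of $O_1$ into $O_2$. This mean tends to infinity, and the second moment is $1+o(1)$ times its square. So the two orbits merge with probability $1-o(1)$. Hence some value of $y$ creates an orbit containing $90\%$ of $\Omega'$.

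Each further copy of $y$ sends a given outside point into this orbit with probability at least $0.4$. So each further value can be chosen to multiply the number of outside points by at most $0.6$, and $O(\log(1/\eta))$ values suffice.
\end{proof}

\end{document}
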